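\documentclass[12pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm,esint}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\p}{\partial}
\newcommand{\n}{\nabla}
\newcommand{\f}{\varphi}
\newcommand{\e}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}

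\begin{document}

\title[Anomalous dissipation with a single-mode force]{Anomalous dissipation for rotating Navier--Stokes flows driven by a single Fourier mode}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the zeroth law of turbulence, with a steady large-scale force independent of the viscosity, for the Navier--Stokes equations on $\T^3$ in a rotating frame. For the Kolmogorov force $F\sin x_1\,e_2$, any nonzero rotation rate, a sufficiently fast mean flow along the axis, and every small viscosity, we construct a smooth stationary solution. These solutions are uniformly bounded, and their dissipation rates converge to a positive limit. The non-rotating case is not covered.
\end{abstract}

\maketitle

\section{Introduction}

We consider the Navier--Stokes equations in a frame rotating about the first coordinate axis,
\begin{align}
\p_t u+u\cdot\n u+\Omega\,e_1\times u+\n p&=\nu\Delta u+f,\label{ns}\\
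\diver u&=0,\label{div}
\end{align}
on $\T^3=(\R/2\pi\Z)^3$. The force $f$ is smooth, divergence-free, has zero mean, and depends neither on $t$ nor on $\nu$. The average of $u_1$ is conserved, and we prescribe
\begin{equation}\label{mean}
\fint_{\T^3}u\,dx=We_1 .
\end{equation}
The Coriolis term does no work. Hence a stationary solution satisfies the usual energy balance
\begin{equation}\label{balance}
\nu\fint_{\T^3}|\n u|^2\,dx=\fint_{\T^3}f\cdot u\,dx .
\end{equation}

Kolmogorov's theory \cite{k41} rests on the hypothesis, known as the zeroth law, that a fluid stirred at large scales can keep dissipating energy at a fixed rate as $\nu\to0$ while its velocity stays bounded. Upper bounds of the predicted order are classical \cite{df}. The difficulty is to exhibit solutions for which \eqref{balance}, or its long-time average, stays away from zero; see \cite{drivas} for a recent account. This law was the stated motivation of Shvydkoy's work \cite{shv} on active scalar equations. There the convex integration method of De Lellis and Sz\'ekelyhidi \cite{ds} yields bounded solutions that do not conserve the $L^2$ norm. The inviscid theory has since reached Onsager's exponent $1/3$ for the Euler equations \cite{isett} and for active scalars \cite{iv,zhao}, but the solutions it produces are not known to be limits of viscous ones.

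On the viscous side, Bru\`e and De Lellis \cite{bdl} obtained anomalous dissipation for forced Navier--Stokes flows by using the third velocity component as a passive scalar. Their method has been extended to Onsager-critical regularity \cite{bccds,cp}, to long-time averages \cite{chesk}, and to time-independent forces \cite{js}; see also \cite{li}. In these works the force varies with $\nu$ and is controlled only in H\"older or weaker norms: it builds the small scales itself. For fixed smooth forces, the known theorems on long-time averages in related two-dimensional models assert the absence of an anomaly \cite{cr,ctv}. We know of no earlier Navier--Stokes example, with or without rotation, in which a fixed smooth force sustains a positive dissipation rate for all time at bounded energy.

Our main result gives such an example, with a force of wavenumber one.

\begin{theorem}\label{t:main}
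Let $\Omega\neq0$, $F\neq0$ and $f=F\sin x_1\,e_2$. For every sufficiently large $W$ there is $\e_0>0$ with the following property. For each $\e\in(0,\e_0)$ and all sufficiently small $\nu>0$ there is a smooth stationary solution $u^\nu$ of \eqref{ns}--\eqref{mean}, and
\begin{enumerate}
\item $\sup_\nu\|u^\nu\|_{L^\infty}<\infty$;
\item $\displaystyle\lim_{\nu\to0}\ \nu\fint_{\T^3}|\n u^\nu|^2\,dx=\e$.
\end{enumerate}
\end{theorem}

The rotation may be arbitrarily weak, and the limit is taken over all viscosities. The mean flow can be removed by a Galilean transformation. Indeed, $u^\nu(x+Wte_1)-We_1$ is a time-periodic solution with zero mean, the same dissipation, and the force $F\sin(x_1+Wt)\,e_2$.

Along a sequence of viscosities neither the size of $W$ nor the special form of $f$ matters. Let $\cF$ be the Fr\'echet space of smooth fields $f=(0,f_2(x_1),f_3(x_1))$ with $f(x_1+\pi)=-f(x_1)$.

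\begin{theorem}\label{t:gen}
Let $\Omega\ne0$ and $W>0$, and suppose that $\Omega/W$ is not an odd integer. There is an open dense subset of $\cF$, containing $F\sin x_1\,e_2$ for all $F$ outside a discrete set, such that for every $f$ in this subset the conclusion of Theorem~\ref{t:main} holds along a sequence $\nu_j\sim\mathrm{const}\cdot j^{-2}$, which depends on $\e$.
\end{theorem}

As in \cite{shv}, the building block is an oscillatory wave of order-one amplitude. Here its wavelength is of order $\sqrt\nu$, so that viscous damping is an order-one effect, and the wave has to solve the equations exactly. The mean flow carries its sheets periodically through the force, and the Coriolis coupling gives the wave a net gain of energy on each passage. Since the flow never reverses, $x_1$ plays the role of time. The limit $\nu\to0$ is then a periodic parabolic problem with no loss of derivatives, and we can bifurcate from the laminar flow uniformly in $\nu$.

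Several ingredients are classical. The amplitude equation of Section~\ref{s:spec} is the short-wave instability equation of \cite{fv,lh}, which was applied to waves in a rotating fluid in \cite{lf}. The balance between growth and viscous damping of short waves of large amplitude appears in the formal theory of G\"ortler vortices \cite{hl}. Bifurcation from the Kolmogorov flow at finite Reynolds number goes back to \cite{yud}, and our argument is a uniform version of the one in \cite{crab}.

The same balance occurs for active scalars, as the next two examples show.

\begin{example}
Our solutions depend on two coordinates, but their third component is not passive. The planar system \eqref{v}--\eqref{th} below is the stationary Boussinesq system for a stably stratified fluid with unit Prandtl number, with $\theta$ as the buoyancy. The proofs apply to it without change.
\end{example}

\begin{example}
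For the porous media equation, one of the models of \cite{shv}, the balance can be written in closed form if boundaries are allowed. On $\T\times(0,\pi)$ consider
\[
u\cdot\n\rho-\kappa\Delta\rho=-\sin y\cos y,\qquad u=-\n p-(0,\rho),\qquad \diver u=0,
\]
with $u_2=0$ and $\rho=y$ on the boundary. For $\lambda\in\N$ put $\beta=\lambda^2/(\lambda^2+1)$ and $\kappa=\beta/(\lambda^2+1)$. Substitution shows that
\[
\rho=y+\beta^{-1/2}\sin y\cos\lambda x,\qquad
u=\beta^{1/2}\big(\lambda^{-1}\cos y\sin\lambda x,\ -\sin y\cos\lambda x\big)
\]
is a solution, and that $\kappa\fint|\n\rho|^2=\kappa+\frac14$.
\end{example}

Let us say what is not proved. The case $\Omega=0$ is beyond the method, because the instability we use then disappears. The solutions are particular ones: the same force has a laminar solution with dissipation $O(\nu)$, and we make no claim of stability. Finally, $u^\nu$ oscillates with order-one amplitude and does not converge strongly, so the theorems say nothing about the exponent $1/3$.

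\section{Oscillatory waves}\label{s:waves}

Let $f\in\cF$, fix a sign $\varsigma=\pm1$, and introduce the orthonormal frame
\[
e_1,\qquad e_y=\frac{e_2+\varsigma e_3}{\sqrt2},\qquad e_z=e_1\times e_y=\frac{e_3-\varsigma e_2}{\sqrt2}.
\]
We look for stationary solutions $u=W(v_1e_1+v_2e_y+\theta e_z)$ that depend only on $x=x_1$ and $y=(x_2+\varsigma x_3)/\sqrt2$. Put
\[
\mu=\frac\nu W,\qquad \eta=\frac\Omega W,\qquad g_1=\frac{f\cdot e_y}{W^2},\qquad g_2=\frac{f\cdot e_z}{W^2}.
\]
Throughout the paper $\eta$ is not an odd integer. With a rescaled pressure, the equations become
\begin{align}
v\cdot\n v+\n p-\mu\Delta v&=(0,\ g_1+\eta\theta),\qquad \diver v=0,\label{v}\\
v\cdot\n\theta+\eta v_2-\mu\Delta\theta&=g_2 .\label{th}
\end{align}

The solution will oscillate across the streamlines of its $y$-average. We denote the fast variable by $Y$ and work with functions on $\T^2_{x,Y}$. Write $\av g$ for the average in $Y$, and set
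\[
Pg=g-\av g,\qquad J(\f,g)=\f_Yg_x-\f_xg_Y .
\]
For $\delta\in[0,1]$ and a function $s=s(x)$ define
\[
D_s=\delta\p_x-s\p_Y,\qquad \Delta_s=D_s^2+\p_Y^2 .
\]
We call $g$ \emph{skew} if $g(x+\pi,-Y)=-g(x,Y)$. A function of $x$ alone is skew when it has only odd harmonics. In particular $g_1$ and $g_2$ are skew.

Given $c>0$, consider the following system for skew functions $\f(x,Y)$, $\theta(x,Y)$ and $s(x)$ with $\av\f=0$, in which $\zeta=\Delta_s\f$:
\begin{align}
\zeta_x+PJ(\f,\zeta)-c\Delta_s\zeta-\delta s''\f_Y+\eta D_sP\theta&=0,\label{e1}\\
\theta_x+J(\f,\theta)-c\Delta_s\theta+\eta(s-D_s\f)&=g_2,\label{e2}\\
s'-c\delta^2s''-\av{\f_YD_s\f}'-\eta\av\theta&=g_1 .\label{e3}
\end{align}
The operators $D_s$ and $J(\f,\cdot)$ preserve skewness, as does multiplication by $\f_Y$. So every term in the system is skew.

\begin{lemma}\label{l:wave}
Let $\lambda\in\sqrt2\,\N$ and $\delta=1/\lambda$. Let $(\f,\theta,s)$ be a classical solution of \eqref{e1}--\eqref{e3}, let $h'=s$, and put
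\[
U=(1+\f_Y,\ s-D_s\f,\ \theta).
\]
Then $u=W\,U\big(x,\lambda(y-h(x))\big)$, read in the frame $(e_1,e_y,e_z)$, is a smooth stationary solution of \eqref{ns}--\eqref{mean} with $\nu=Wc\delta^2$. Moreover
\begin{equation}\label{diss}
\nu\fint_{\T^3}|\n u|^2=W^3c\fint_{\T^2}\big(|D_sU|^2+|U_Y|^2\big).
\end{equation}
\end{lemma}

\begin{proof}
The function $h$ is periodic because $s$ is skew, and $\lambda y$ is an integer multiple of $x_2+\varsigma x_3$. So $u$ is defined on $\T^3$. Its average is $We_1$, since $s$ and $\theta$ are skew and $\av{D_s\f}=0$.

Under the substitution $Y=\lambda(y-h(x))$, the physical derivatives $\p_x$ and $\p_y$ become $\lambda D_s$ and $\lambda\p_Y$. Hence $\mu\Delta=c\Delta_s$, and \eqref{diss} follows. The field $v$ is the sum of $(1,s)$ and a field with stream function $\delta\f$. It is therefore divergence-free, with vorticity $s'-\lambda\zeta$. The terms of order $\lambda$ cancel in the advection operator:
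\[
v\cdot\n=\lambda(1+\f_Y)D_s+\lambda(s-D_s\f)\p_Y=\p_x+J(\f,\cdot).
\]
Thus \eqref{e2} is \eqref{th}.

Let $R=v\cdot\n v-\mu\Delta v-(0,g_1+\eta\theta)$. Since $\av{v_1v_2}=s-\av{\f_YD_s\f}$, equation \eqref{e3} says that $\av{R_2}=0$. Then $\operatorname{curl}R$ has zero average in $Y$, and it equals $-\lambda$ times the left side of \eqref{e1}. So $R$ is curl-free. Both components of $R$ have zero mean, hence $R$ is the gradient of a periodic function, and \eqref{v} holds. Smoothness follows from elliptic regularity.
\end{proof}

By \eqref{diss}, it suffices to solve \eqref{e1}--\eqref{e3} for small $\delta$ with $c$ and $U_Y$ of order one. No negative power of $\delta$ appears in this system, and we first study it at $\delta=0$.

\section{Spectral considerations}\label{s:spec}

For all $c$ and $\delta$ the system has the \emph{laminar solution} $\f=0$, $\theta=\Theta(x)$, $s=s(x)$, where $Z=s+i\Theta$ solves
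\[
Z'-c\delta^2Z''+i\eta Z=g_1+ig_2 .
\]
This equation is uniquely solvable in odd harmonics, because $\eta$ is not an odd integer. The solution depends smoothly on $c\delta^2\geq0$ in every $C^k$ norm.

Let $\cL_\delta(c)$ be the linearization of \eqref{e1}--\eqref{e3} at the laminar solution. It splits into two blocks. On the $Y$-averages $(\dot s,\dot\Theta)$ it acts by
\begin{equation}\label{Lmean}
\big(\dot s'-c\delta^2\dot s''-\eta\dot\Theta,\ \ \dot\Theta'-c\delta^2\dot\Theta''+\eta\dot s\big),
\end{equation}
which has no skew kernel. On the fluctuations $(\f,\vt)$, where $\vt=P\theta$, it acts by
\begin{equation}\label{Lfluc}
\begin{pmatrix}
(\p_x-c\Delta_s)\Delta_s\f-\delta s''\f_Y+\eta D_s\vt\\[2pt]
(\p_x-c\Delta_s)\vt+\Theta'\f_Y-\eta D_s\f
\end{pmatrix}.
\end{equation}

Now let $\delta=0$. Then $s$ and $\Theta$ do not depend on $c$, and $\Delta_s=m\p_Y^2$ with $m=1+s^2$. Put $q=m\f_Y$ and integrate the first line of \eqref{Lfluc} in $Y$. For an element of the kernel, the coefficient $\mathbf p(x)\in\R^2$ of $\cos nY$ or of $\sin nY$ in $(q,\vt)$ solves
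\begin{equation}\label{ode}
\mathbf p'=(A-cn^2m)\,\mathbf p,\qquad
A=\begin{pmatrix}0&\eta s\\ -(\Theta'+\eta s)/m&0\end{pmatrix}.
\end{equation}
Let $\Sigma=\operatorname{diag}(1,-1)$. Then $A(x+\pi)=\Sigma A(x)\Sigma$, and $m$ is $\pi$-periodic. Skewness of $\f$ and $\vt$ is therefore equivalent to
\begin{equation}\label{bc}
\Sigma\mathbf p(\pi)=\pm\mathbf p(0),
\end{equation}
with the upper sign for the cosine and the lower sign for the sine.

Let $\Phi'=A\Phi$, $\Phi(0)=I$, and define
\[
N=\Sigma\,\Phi(\pi).
\]
Since $\tr A=0$, we have $\det N=-1$. So the eigenvalues of $N$ are real and distinct, with product $-1$. If $\tr N=0$, they are $\pm1$. If $\tr N\neq0$, exactly one of them, say $\rho$, has modulus greater than one, and we set
\[
c_0=\frac{\log|\rho|}{\int_0^\pi m\,dx}>0 .
\]
For $\eta=0$ the matrix $A$ is strictly triangular and $\tr N=0$. This is why rotation is needed.

\begin{lemma}\label{l:ker}
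Let $c>0$. The kernel of $\cL_0(c)$ contains a nonzero $n$-th harmonic in $Y$ if and only if $\tr N\ne0$ and $cn^2=c_0$. If $\tr N\neq0$, the kernel of $\cL_0(c_0)$ is spanned by a single smooth first harmonic $\mathbf e$, and $\p_c\cL_0(c_0)\mathbf e$ is not in the range of $\cL_0(c_0)$.
\end{lemma}

\begin{proof}
Put $I_m=\int_0^\pi m\,dx$. For a solution of \eqref{ode}, condition \eqref{bc} reads
\[
N\mathbf p(0)=\pm e^{cn^2I_m}\mathbf p(0).
\]
This proves the assertions about the kernel. The sign of $\rho$ decides between the sine and the cosine.

Suppose that $\p_c\cL_0(c_0)\mathbf e$ is in the range, and let $\mathbf p$ correspond to $\mathbf e$. Projecting on the same harmonic, we find $\tilde{\mathbf p}$ that satisfies \eqref{bc} with the same sign and
\[
\tilde{\mathbf p}'=(A-c_0m)\tilde{\mathbf p}+m\mathbf p .
\]
Then $\tilde{\mathbf p}-(\int_0^xm)\,\mathbf p$ solves \eqref{ode} with $n=1$ and $c=c_0$. Evaluating it at $x=\pi$ gives
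\[
(N-\rho)\tilde{\mathbf p}(0)=-\rho I_m\,\mathbf p(0).
\]
This is impossible, because $\mathbf p(0)$ is an eigenvector for the simple eigenvalue $\rho$.
\end{proof}

\section{Functional considerations}\label{s:func}

In this section we assume $\tr N\neq0$. Constants may depend on $g_1$, $g_2$ and $\eta$, but never on $\delta\in[0,1]$.

The terms with $\delta\p_x$ are a singular perturbation, so we use norms adapted to them. Let $\n_\delta=(\delta\p_x,\p_Y)$. For integers $j\geq0$ define Hilbert spaces $H_j$ and $X_j$ by
\begin{gather*}
\|g\|_{H_j}=\|(1-\delta^2\p_x^2-\p_Y^2)^{j/2}g\|_{H^2(\T^2)},\\
\|g\|_{X_j}^2=\|g\|_{H_{j+2}}^2+\|g_x\|_{H_j}^2 .
\end{gather*}
The space $H_0=H^2(\T^2)$ does not depend on $\delta$, and it embeds in $L^\infty$. The following hold uniformly in $\delta$.
\begin{itemize}
\item[(a)] $H_j$ and $X_j$ are algebras.
\item[(b)] The components of $\n_\delta$ map $H_{j+1}$ to $H_j$, and $X_{j+1}$ to $X_j$.
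\item[(c)] On functions with frequencies $(k,n)$ in the region $|k|+|n|>R$, the inclusion $X_0\subset H_1$ has norm at most $CR^{-1/2}$.
\end{itemize}
Indeed, (a) follows from the Leibniz rule and the algebra property of $H^2$, and (b) is clear. For (c), put $\Lambda^2=1+\delta^2k^2+n^2$ and note that $\Lambda^2/(\Lambda^4+k^2)\leq C/(\Lambda^2+|k|)$.

Let $\cX$ be the space of real skew triples $(\f,\theta,s)\in X_2\times X_0\times X_1$. Let $\cY$ be the space of real skew triples in $H_0\times H_0\times H_1$. In both spaces the first component has zero average in $Y$, and the third depends only on $x$. For $z\in\cX$, let $\cM(z,c,\delta)$ be the difference of the two sides of \eqref{e1}--\eqref{e3}, evaluated at the laminar solution plus $z$. Thus $\cM(0,c,\delta)=0$ and $\p_z\cM(0,c,\delta)=\cL_\delta(c)$.

The map $\cM$ is a polynomial in $z$ from $\cX$ to $\cY$. Its coefficients and their derivatives in $c$ are bounded uniformly in $\delta$, for $c$ near $c_0$. To see this, note that by (a) and (b)
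\[
\f_Y,\ D_s\f\in X_1,\qquad \zeta\in X_0 .
\]
For $g\in X_0$ the functions $g_x$, $J(\f,g)$, $D_sg$ and $\Delta_sg$ lie in $H_0$. Also $\delta s''\in H_0$, because $s'\in H_1$. This covers \eqref{e1} and \eqref{e2}. In \eqref{e3}, the terms $s'$, $\delta^2s''$, $\av{\f_YD_s\f}'$ and $\av\theta$ all lie in $H_1$.

We identify the spaces for different $\delta$ by the positive Fourier multipliers that map them isometrically to $L^2$. Under this identification a fixed smooth function depends continuously on $\delta$. Each multilinear term of $\cM$ is uniformly bounded, and it is continuous in $\delta$ on trigonometric polynomials. By density, $\cM$ is jointly continuous in $(z,c,\delta)$ up to $\delta=0$. In particular $\cL_\delta=\cL_\delta(c_0)$ is strongly continuous in $\delta$. The next two lemmas compensate for the lack of continuity in the operator norm.

\begin{lemma}\label{l:princ}
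Let $s$ be the laminar slope for $c=c_0$. On functions with zero average in $Y$, the operators
\[
\Delta_s:X_2\to X_0,\qquad L=\p_x-c_0\Delta_s:X_0\to H_0
\]
are isomorphisms, with inverses bounded uniformly in $\delta$.
\end{lemma}

\begin{proof}
For $s=0$ the claim follows from the symbols. By the method of continuity, applied to $ts$ with $t\in[0,1]$, it is enough to prove a priori bounds for smooth $g$ with $\av g=0$. Write $\|\cdot\|$ for the $L^2$ norm. The operator $D_s$ is antisymmetric, so
\[
-(\Delta_sg,g)=\|D_sg\|^2+\|g_Y\|^2\simeq\|\n_\delta g\|^2\geq\|g\|^2 .
\]
Thus $\Delta_s$ is uniformly elliptic with respect to $\n_\delta$, and its coefficients are bounded in every $C^k$. Testing with $g$, $\p_Y^2g$ and $\delta^2\p_x^2g$, and repeating after applying $\n_\delta$, gives the usual estimates
\begin{equation}\label{ell}
\sum_{i\le j+2}\|\n_\delta^ig\|\leq C_j\sum_{i\leq j}\|\n_\delta^i\Delta_sg\| .
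\end{equation}

Pairing $Lg$ with $g$ gives $\|\n_\delta g\|\leq C\|Lg\|$. Next, $[\p_x,D_s]=-s'\p_Y$ implies $-(\Delta_sg,g_x)=(D_sg,s'g_Y)$. So pairing $Lg$ with $g_x$ gives
\[
\|g_x\|^2\leq\|Lg\|\,\|g_x\|+C\|\n_\delta g\|^2 .
\]
Hence $\|g_x\|+\|\Delta_sg\|\leq C\|Lg\|$, and by \eqref{ell}
\begin{equation}\label{par}
\|g_x\|+\sum_{i\le2}\|\n_\delta^ig\|\leq C\|Lg\| .
\end{equation}

Finally, $\p_Y$ commutes with both operators, while
\[
[\p_x,\Delta_s]=-2s'\delta\p_x\p_Y-\delta s''\p_Y+2ss'\p_Y^2
\]
has order two in $\n_\delta$ and contains no other derivative. We may therefore differentiate the equations and apply \eqref{ell} and \eqref{par}, by induction on the number of $x$-derivatives. This yields the bounds in the stated norms.
\end{proof}

Let $\ell(z)$ be a real Fourier coefficient of the fluctuation of $z$, normalized so that $\ell(\mathbf e)=1$. Put $\cX'=\ker\ell$. This subspace is respected by our identification.

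\begin{lemma}\label{l:inv}
For small $\delta\geq0$ the operator
\[
T_\delta:\cX'\times\R\to\cY,\qquad T_\delta(z,c')=\cL_\delta z+c'\,\p_c\cL_\delta\,\mathbf e,
\]
is invertible. The inverses are uniformly bounded and strongly continuous in $\delta$.
\end{lemma}

\begin{proof}
Write $\cL_\delta=Q_\delta+K_\delta$. Here $Q_\delta$ acts as $L\Delta_s$ on $\f$, as $L$ on $\vt$, and as $\p_x-c_0\delta^2\p_x^2$ on $\dot s$ and $\dot\Theta$. On odd harmonics, the symbol of the last operator has modulus comparable to $|k|+\Lambda^2$. Together with Lemma~\ref{l:princ}, this shows that $Q_\delta:\cX\to\cY$ has a uniformly bounded inverse. Since $Q_\delta$ is strongly continuous, so is $Q_\delta^{-1}$.

By \eqref{Lmean} and \eqref{Lfluc}, $\|K_\delta z\|_\cY$ is controlled by the $H_1$ norms of the components of $z$. Let $\Pi_R$ be the projection on the frequencies $|k|+|n|\leq R$. By (c),
\[
\|K_\delta(1-\Pi_R)\|\leq CR^{-1/2}.
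\]
The operator $Q_\delta^{-1}K_\delta\Pi_R$ is strongly continuous and factors through a fixed finite-dimensional space, so it is continuous in norm. Letting $R\to\infty$, we see that $Q_\delta^{-1}K_\delta$ is compact and continuous in norm.

In particular $\cL_0$ is Fredholm of index zero, and Lemma~\ref{l:ker} shows that $T_0$ is invertible. The operator
\[
Q_\delta^{-1}T_\delta(z,c')=(1+Q_\delta^{-1}K_\delta)z+c'\,Q_\delta^{-1}\p_c\cL_\delta\,\mathbf e
\]
is continuous in norm and invertible at $\delta=0$. The lemma follows.
\end{proof}

\begin{proposition}\label{p:branch}
There are $a_0,\delta_0>0$ such that for $|a|\leq a_0$ and $0\leq\delta\leq\delta_0$ the equation $\cM(z,c,\delta)=0$ has a solution $z(a,\delta)$, $c(a,\delta)>0$ with $\ell(z)=a$. It is continuous in $(a,\delta)$, and analytic in $a$ at $\delta=0$, with $c(0,0)=c_0$. The corresponding profiles $U$ are uniformly bounded in $L^\infty$. The function
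\[
\cE(a,\delta)=W^3c(a,\delta)\fint_{\T^2}\big(|D_sU|^2+|U_Y|^2\big)
\]
is continuous, $\cE(0,0)=0$, and $\cE(a,0)>0$ for $a\neq0$.
\end{proposition}

\begin{proof}
For $z'\in\cX'$ set
\[
\cG(z',c;a,\delta)=a^{-1}\cM\big(a(\mathbf e+z'),c,\delta\big).
\]
This is a polynomial in $(z',a)$, jointly continuous in all variables, and $\cG(0,c_0;0,0)=\cL_0\mathbf e=0$. Its derivative in $(z',c)$ differs from $T_\delta$ by $O(\|z'\|+|c-c_0|+|a|)$ in norm, uniformly in $\delta$. By Lemma~\ref{l:inv}, the map
\[
(z',c)\mapsto(z',c)-T_\delta^{-1}\cG(z',c;a,\delta)
\]
is a contraction with constant $1/2$ on a fixed ball about $(0,c_0)$, provided $a$ and $\delta$ are small. It maps the ball into itself once $\cG(0,c_0;a,\delta)$ is small, which also holds for small $a$ and $\delta$. The map is jointly continuous, hence so is its fixed point. At $\delta=0$ it is polynomial in all variables, and the fixed point is analytic in $a$.

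The functions $U$, $D_sU$ and $U_Y$ are polynomials in $z$ with values in $H_0$ and with uniformly bounded coefficients. As for $\cM$, they are continuous in $(a,\delta)$. This gives the $L^\infty$ bound and the continuity of $\cE$.

At $\delta=0$ we have $D_sU=-sU_Y$ and $U_Y=(\f_{YY},s\f_{YY},\theta_Y)$. This vanishes for the laminar solution, which corresponds to $a=0$. It does not vanish when $\ell(z)=a\neq0$.
\end{proof}

For $\delta>0$ we have $\f\in H^6$, $\theta\in H^4$ and $s\in H^5$. So these solutions are classical, and Lemma~\ref{l:wave} applies to them.

\section{Conclusion of the proofs}\label{s:end}

Two points remain. We must verify that $\tr N\neq0$. To reach every small viscosity, we must also show that $c(a,0)$ is not constant. For the Kolmogorov force,
\[
g_1=\alpha\sin x,\qquad g_2=-\varsigma\alpha\sin x,\qquad \alpha=\frac F{\sqrt2\,W^2},
\]
and we now choose $\varsigma=\sgn\big(\eta(1-\eta^2)\big)$.

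\begin{lemma}\label{l:weak}
Let $\eta_*\in\R$ not be an odd integer. Let $\alpha\neq0$ and $\eta\neq0$ vary so that $\eta$ keeps its sign and
\[
\eta\to\eta_*,\qquad\alpha\to0,\qquad\alpha^2/\eta\to0 .
\]
Then eventually $\tr N\neq0$. With a suitable choice of $\ell$, the coefficient of $a^2$ in $c(a,0)/c_0$ converges to
\[
\frac{11}{12}-\frac1{2(1-\eta_*^2)} .
\]
\end{lemma}

\begin{proof}
Let $\delta=0$, $w=\f_Y$ and $m=1+s^2$, where $s$ is now one of the unknowns. After integrating \eqref{e1} in $Y$, the system becomes
\begin{align*}
(mw)_x+P\big[\tfrac12m'w^2+m(ww_x-\f_xw_Y)\big]-cm^2w_{YY}&=\eta sP\theta,\\
(1+w)(\theta_x+\eta s)-\f_x\theta_Y-cm\theta_{YY}&=g_2,\\
\big((1+\av{w^2})s\big)'-\eta\av\theta&=g_1 .
\end{align*}
It has the additional symmetry $Y\to-Y$, $\f\to-\f$. We work with $w$ and $\theta$ even in $Y$. Then $w$ is $\pi$-periodic in $x$, while $\theta$ and $s$ have only odd harmonics in $x$.

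Denote the average in $x$ by a bar, and substitute
\[
w=\bar w(Y)+\alpha^2\tilde w,\qquad s=\alpha S,\qquad \theta=\alpha T,\qquad c=|\eta|\alpha^2C .
\]
Let $\tilde\f$ be the primitive of $\tilde w$ in $Y$ with zero average. The expression in square brackets equals $\alpha^2B+O(\alpha^4)$, where
\[
B=\tfrac12(S^2)'\bar w^2+\bar w\tilde w_x-\tilde\f_x\bar w_Y
\]
has zero average in $x$. We split the first equation into its $x$-average, which we divide by $|\eta|\alpha^2$, and the rest, which we divide by $\alpha^2$. The system takes the form
\begin{align}
C\bar w_{YY}+\sgn(\eta)\,\overline{S\,PT}&=\dots,\label{r1}\\
\tilde w_x+(S^2)'\bar w+PB-\eta\big(S\,PT-\overline{S\,PT}\big)&=\dots,\label{r2}\\
(1+\bar w)(T_x+\eta S)+\varsigma\sin x&=\dots,\label{r3}\\
(1+\av{\bar w^2})S'-\eta\av T-\sin x&=\dots.\label{r4}
\end{align}
The dots are polynomials in the unknowns and their derivatives, of first order in $\p_x$. Their coefficients are $O(\alpha^2+\alpha^2/|\eta|)$.

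\emph{The limit system.} Set the right sides to zero and $\eta=\eta_*$, keeping the signs $\sgn\eta$ and $\varsigma$. Let $\bar w$ be small. By \eqref{r3},
\[
T=-\eta_*\p_x^{-1}S+\frac{\varsigma\cos x}{1+\bar w}.
\]
Inserting this in \eqref{r4}, we find that $S$ is a first harmonic in $x$, and that its coefficient of $\cos x$ is $-(1-\eta_*^2+\av{\bar w^2})^{-1}$. By the choice of $\varsigma$, equation \eqref{r1} becomes
\begin{equation}\label{profile}
K\bar w_{YY}=P\frac1{1+\bar w},\qquad K=2C\,\big|1-\eta_*^2+\av{\bar w^2}\big| .
\end{equation}
Its linearization at $\bar w=0$ vanishes on $\cos Y$ exactly when
\[
C=C_*:=\frac1{2|1-\eta_*^2|}.
\]
To find the branch through this point, put $\bar w=a\cos Y+ba^2\cos2Y+O(a^3)$, where $a$ is the exact coefficient of $\cos Y$. Expand $(1+\bar w)^{-1}=1-\bar w+\bar w^2-\bar w^3+\dots$. The second harmonic of \eqref{profile} gives $-4b=-b+\frac12$, so $b=-\frac16$. The first harmonic gives
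\[
K=1+\big(\tfrac34-b\big)a^2+O(a^3)=1+\tfrac{11}{12}a^2+O(a^3).
\]
Since $\av{\bar w^2}=a^2/2+O(a^3)$, we obtain
\begin{equation}\label{landau}
\frac C{C_*}=1+\Big(\frac{11}{12}-\frac1{2(1-\eta_*^2)}\Big)a^2+O(a^3).
\end{equation}

\emph{Passage to the limit.} Project \eqref{r1}--\eqref{r4} on the harmonics $\cos nY$ with $n\leq3$. The result is a system for finitely many constants and finitely many $C^1$ functions of $x$, in which the dots are a regular perturbation.

At the limiting parameters and $\bar w=0$, the linearization of \eqref{r2}--\eqref{r4} in $(\tilde w,T,S)$ is invertible. Indeed, it is triangular. The block acting on $(S,\av T)$ is invertible because $\eta_*$ is not an odd integer, and the remaining blocks are $\p_x$ acting on functions with zero average in $x$. So these three equations determine $(\tilde w,T,S)$ analytically in terms of $(\bar w,C)$ and the parameters.

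Equation \eqref{r1} then consists of three scalar equations with the trivial solution $\bar w=0$. In the limit, its linearization is diagonal with entries $C_*-Cn^2$, $n=1,2,3$. Dividing by $a$ and applying the implicit function theorem, we obtain a branch that is analytic in $a$ and in the parameters.

The linearization at the laminar solution does not mix harmonics in $Y$. Hence the tangent to this branch at $a=0$ is a first harmonic in the kernel of the untruncated operator $\cL_0(c)$, for some $c>0$. By Lemma~\ref{l:ker}, $\tr N\ne0$ and $c=c_0$.

Take for $\ell(z)$ the coefficient of $\cos Y$ in $\bar w$. By uniqueness, the branch of Proposition~\ref{p:branch} at $\delta=0$ has the additional symmetry. Its Taylor coefficients $z_j$, $c_j$ in $a$ are found recursively, by inverting $T_0$ on polynomials in the earlier coefficients. By induction, $z_j$ contains only harmonics $n\leq j$. So the projection does not affect $z_1$, $z_2$, $z_3$, $c_1$ or $c_2$, and the same is true for the limit system. The coefficient of $a^2$ in $c(a,0)/c_0$ therefore converges to the one in \eqref{landau}.
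\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:gen}]
Here $\eta\neq0$ is fixed, and so is $\varsigma$. The laminar solution at $\delta=0$ depends linearly on $f$. Therefore $\tr N$ is continuous on $\cF$ and real-analytic along every line in $\cF$. By Lemma~\ref{l:weak} with $\eta=\eta_*$, it does not vanish at $F\sin x_1\,e_2$ for small $F\ne0$. So the set $\{\tr N\ne0\}$ is open and dense, and it contains $F\sin x_1\,e_2$ for all $F$ outside a discrete set.

Let $f$ belong to this set. Apply Proposition~\ref{p:branch} and put $\e_0=\cE(a_0,0)$. Given $\e\in(0,\e_0)$, choose $a_*\in(0,a_0)$ with $\cE(a_*,0)=\e$. For large $j$ set
\[
\delta_j=\frac1{\sqrt2\,j},\qquad \nu_j=W\,c(a_*,\delta_j)\,\delta_j^2 .
\]
Lemma~\ref{l:wave} provides uniformly bounded smooth stationary solutions with viscosities $\nu_j$. Their dissipation rates are $\cE(a_*,\delta_j)$, which converge to $\e$.
\end{proof}

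\begin{proof}[Proof of Theorem~\ref{t:main}]
Fix $F$ and $\Omega$. As $W\to\infty$,
\[
\eta=\frac\Omega W\to0,\qquad\alpha\to0,\qquad\frac{\alpha^2}\eta=\frac{F^2}{2\Omega W^3}\to0 .
\]
Lemma~\ref{l:weak} applies with $\eta_*=0$, and the limit of the coefficient is $5/12$. So for every large $W$ we have $\tr N\neq0$, and the analytic function $c(\cdot,0)$ is not constant. After decreasing $a_0$, it is strictly monotone on $[0,a_0]$. Define $\e_0$ and $a_*$ as in the previous proof.

Given a small $\nu$, let $\lambda$ be a point of $\sqrt2\,\N$ nearest to $(Wc(a_*,0)/\nu)^{1/2}$, and put $\delta=1/\lambda$. As $\nu\to0$, we have $\delta\to0$ and
\[
\frac\nu{W\delta^2}\to c(a_*,0).
\]
Also $c(\cdot,\delta)\to c(\cdot,0)$ uniformly on $[0,a_0]$. By strict monotonicity and the intermediate value theorem, there are $a_\nu\to a_*$ such that
\[
W\,c(a_\nu,\delta)\,\delta^2=\nu .
\]
Let $u^\nu$ be the solution that Lemma~\ref{l:wave} associates with $z(a_\nu,\delta)$. It is smooth and stationary, it satisfies \eqref{mean}, and it is bounded uniformly in $\nu$. By \eqref{diss},
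\[
\nu\fint_{\T^3}|\n u^\nu|^2\,dx=\cE(a_\nu,\delta)\longrightarrow\cE(a_*,0)=\e .\qedhere
\]
\end{proof}

\end{document}
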